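\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\newcommand{\CRS}{\mathcal C}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}[1]{\medskip\noindent\textbf{\boldmath #1}}

\title{Braid groups in mapping class groups of exponential genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible homomorphisms from the braid group $B_n$ to the pure mapping class group of a surface of genus $g$, for $g$ up to a bound of order $2^n/\sqrt n$. Up to transvection, each non-cyclic one is the monodromy of a family $y^d=(x-x_1)\cdots(x-x_n)$ or its mirror image. The bound is optimal up to a factor of order $n^{3/2}$. For $n\ge18$ and $g<n(n-3)/2$ we classify all homomorphisms, reducible or not. These results extend a theorem of Chen and Mukherjea, which requires $g<n-2$.
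\end{abstract}

\maketitle

\section{Introduction}

Let $B_n$ be the braid group, with standard generators $\sigma_1,\dots,\sigma_{n-1}$. Let $S_{g,p}$ be the oriented surface of genus $g$ with $p$ punctures, always assumed to have negative Euler characteristic. Write $\Mod(S_{g,p})$ for its mapping class group and $\PMod(S_{g,p})$ for the subgroup fixing each puncture. The homomorphisms $B_n\to\PMod(S_{g,p})$ are the monodromies of surface bundles over the configuration space $\Conf_n(\mathbb C)$.

A homomorphism $\rho$ is \emph{cyclic} if its image is cyclic, and \emph{irreducible} if its image preserves no nonempty multicurve. If $\phi$ centralizes the image, then $\sigma_i\mapsto\phi\rho(\sigma_i)$ is a \emph{transvection} of $\rho$. The \emph{standard} homomorphisms $\rho_{\pm s}$ send the $\sigma_i$ to the Dehn twists about a chain of curves, or to their inverses. Castel \cite{Castel} proved that for $n\ge6$ and $g\le n/2$ every homomorphism is trivial or standard up to transvection. Chen and Mukherjea \cite{CM} proved the same for $n\ge26$ and $g\le2\lfloor n/2\rfloor-3$. Just beyond their range other homomorphisms appear. In this paper we determine what they are.

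Let $D_n$ be a disk with $n$ marked points $x_1,\dots,x_n$, and let $\Sigma_d\to D_n$ be the branched cover $y^d=(x-x_1)\cdots(x-x_n)$. It has $\gcd(d,n)$ boundary components and genus
\[
g_d=\tfrac12\big((d-1)(n-1)+1-\gcd(d,n)\big).
\]
Each braid $b$ has a unique lift $\tilde b$ which is the identity on $\partial\Sigma_d$. An embedding of $\Sigma_d$ in $S_{g,p}$, of either orientation, therefore gives a homomorphism $B_n\to\PMod(S_{g,p})$. For $d\ge2$ we call it \emph{superelliptic}. The case $d=2$ gives $\rho_{\pm s}$.

\begin{theorem}\label{main1}
Let $n\ge14$ and suppose that
\begin{equation}\label{range}
6g+2<\binom{n-4}{\lfloor n/2\rfloor-5}.
\end{equation}
Then every irreducible homomorphism $\rho:B_n\to\PMod(S_{g,p})$ is cyclic or a transvection of a superelliptic homomorphism. In the second case $g=g_d$ and $p\le\gcd(d,n)$ for some $d\ge2$.
\end{theorem}

To describe reducible homomorphisms we need one more construction. Represent $\sigma_i$ by a homeomorphism that exchanges small disks about $x_i$ and $x_{i+1}$ by translations. Remove the preimages of the $n$ small disks from $\Sigma_d$, to get a surface $\Sigma_d^\circ$ with $n$ \emph{holes}. The $\tilde\sigma_i$ act on $\Sigma_d^\circ$ and satisfy the braid relations up to isotopy relative to the boundary.

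Now embed in $S_{g,p}$ finitely many disjoint surfaces $\Sigma_d$ ($d\ge2$) and $\Sigma_d^\circ$ ($d\ge1$), with any degrees and orientations. Require that the $j$-th holes together bound a compact subsurface $X_j$ of the complement, possibly disconnected or empty. Choose homeomorphisms $u_i:X_i\to X_{i+1}$ and $v_i:X_{i+1}\to X_i$ extending $\tilde\sigma_i$, such that
\begin{equation}\label{uv}
u_iv_i\text{ is isotopic to }v_{i+1}u_{i+1}\text{ relative to }\partial X_{i+1}.
\end{equation}
Let $\sigma_i$ act by $\tilde\sigma_i$ on the embedded surfaces, by $u_i$ and $v_i$ on $X_i$ and $X_{i+1}$, and by the identity elsewhere. Condition \eqref{uv} is the braid relation on $X_{i+1}$, and the other relations are automatic. We call the resulting homomorphism a \emph{superelliptic sum}. Once the $X_j$ are identified by the $u_i$, the only remaining choice is $v_1u_1$. The empty sum is the trivial homomorphism.

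\begin{theorem}\label{main2}
Let $n\ge18$ and $g<n(n-3)/2$. Then every homomorphism $B_n\to\PMod(S_{g,p})$ is a transvection of a superelliptic sum. The same holds for $14\le n\le17$ under \eqref{range}.
\end{theorem}

\p{Three remarks about Theorems \ref{main1} and \ref{main2}.}
\begin{itemize}
\item The right side of \eqref{range} has order $2^n/\sqrt n$. The conclusion of Theorem \ref{main1} is false for $g=1+2^{n-3}(n-4)$. Thus the first genus in which it fails is $2^{n+O(\log n)}$.
\item For odd $n$, the conclusion of Theorem \ref{main2} is false for $g=n(n-3)/2$. Both counterexamples are given in Section \ref{sec:sharp}.
\item For $n=26$, the theorem of \cite{CM} covers $g\le23$, Theorem \ref{main2} covers $g\le298$, and Theorem \ref{main1} covers $g\le53294$. There is no restriction on $p$.
\end{itemize}

We also obtain the exact range in which the conclusion of Castel and Chen--Mukherjea holds.

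\begin{corollary}\label{maincor}
Let $n\ge16$. Put $g_0=n-1$ if $\gcd(n,6)=1$, and $g_0=n-2$ otherwise. For $g<g_0$, every homomorphism $B_n\to\PMod(S_{g,p})$ is trivial or standard up to transvection. This fails for the closed surface of genus $g_0$.
\end{corollary}

\p{Prior results.}
The closest results are those of \cite{Castel} and \cite{CM}. Chen--Kordek--Margalit \cite{CKM} classified homomorphisms $B_n\to B_m$ for $n\ge5$ and $m\le2n$. Recently De Pool--Huxford--Minahan--Schillewaert \cite{DHMS} classified the irreducible ones for all $m$. Their target has genus zero and its punctures are permuted, so neither their theorem nor ours contains the other. De Pool \cite{DP} obtained an exponential range when the source is a pure mapping class group of genus at least four. The superelliptic homomorphisms are studied in \cite{McMullen,GM,CS}. Superelliptic sums combine them with the doubling constructions of \cite{BT} and the cablings of \cite{CKM}.

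\p{Comparison of methods.}
From \cite{CM} we take the plan of studying the canonical reduction systems of $\rho(\sigma_1),\rho(\sigma_3),\dots$ through permutation representations, and of building a transvection by gluing. The symmetry arguments for these elements go back to the totally symmetric sets of Kordek--Margalit \cite{KM}. In \cite{CM} the possible multicurves are then listed by means of the Euler characteristic. No such list is available in our range, so we construct the deck group of the cover directly. The proof that the quotient is planar compares two cycles of arcs. These correspond to the two roots of the center of a braid group, which are also important in \cite{CKM,DHMS}.

\p{Key ingredients of the proof.}
The first ingredient extends the theorems of Artin \cite{Artin} and Lin \cite{Lin} on actions of $B_m$ on at most $2m$ points. We write $\sigma_\gamma$ for the half twist about an arc $\gamma$.

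\begin{theorem}\label{perm}
Let $m\ge5$, and let $B_m$ act transitively on a set $\Omega$ with
\[
|\Omega|<\theta_m:=\binom{m-2}{\lfloor m/2\rfloor-1}.
\]
For each $\omega\in\Omega$ there is a set $E$ of at most $m/2-2$ marked points such that $\sigma_\gamma\omega$ is the same for all arcs $\gamma$ with endpoints outside $E$. One such set $E(\omega)$ is contained in all the others.
\end{theorem}

The map $\omega\mapsto E(\omega)$ is equivariant, so $\binom m{|E(\omega)|}\le|\Omega|$. The second ingredient is the \emph{depth} of $\rho$, which is the largest number of disjoint half twists whose images have a common point of support. Theorem \ref{perm} gives a transvection of depth at most $n/2-5$. We then show, in every genus, that a nontrivial irreducible homomorphism of such depth is superelliptic.

\p{The genus bound.}
We do not determine the exact genus at which Theorem \ref{main1} first fails. The natural candidate is $1+2^{n-3}(n-4)$. We also do not list the reducible homomorphisms beyond the range of Theorem \ref{main2}, where homomorphisms induced from subgroups of finite index begin to occur.

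\p{Outline of the paper.}
Section \ref{sec:prelim} introduces supports and depth, and Section \ref{sec:perm} proves Theorem \ref{perm}. Section \ref{sec:outline} reduces Theorem \ref{main1} to two statements, which are proved in Sections \ref{sec:transv}--\ref{sec:two}. Section \ref{sec:red} proves Theorem \ref{main2}. Section \ref{sec:sharp} contains Corollary \ref{maincor} and the counterexamples.

\section{Arcs, supports and depth}\label{sec:prelim}

In this section we fix notation and prove the elementary facts used throughout.

\subsection{Arcs and half twists}
An \emph{arc} is an embedded path in $D_n$ joining two distinct marked points and missing the others. Disjoint arcs have distinct endpoints. Two arcs are \emph{adjacent} if they meet only in one common endpoint. A \emph{triangle} is a triple of pairwise adjacent arcs bounding a disk with no marked point inside. The half twist about one side of a triangle, or its inverse, takes the second side to the third.

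Let $\alpha_i$ be the arc of $\sigma_i$. For a disk $D\subset D_n$, let $|D|$ be its number of marked points and $B_D$ its braid group. We view $D_k$ as a neighborhood of $\alpha_1\cup\dots\cup\alpha_{k-1}$, and write $z_k$ for the twist about its boundary. The lantern relation reads
\begin{equation}\label{lantern}
z_4\sigma_1^2=z_3z_3'\sigma_3^2,\qquad z_3'\text{ a conjugate of }z_3\text{ in }B_4.
\end{equation}
For $n\ge5$ the commutator subgroup $B_n'$ is perfect and is the normal closure of $\sigma_1\sigma_3^{-1}$; see \cite{Lin}.

\begin{lemma}\label{arcs}
Let $U$ be obtained from $D_n$ by deleting some disjoint arcs and some marked points, so that at least three marked points remain.
\begin{itemize}
\item[(a)] Let $T$ be a finite union of disjoint properly embedded lines in $U$, missing the marked points, with $U-T$ connected. Suppose that a set of isotopy classes of arcs in $U$ contains every arc crossing $T$ at most once, and contains the third side of any triangle of which it contains two sides. Then it contains every arc in $U$.
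\item[(b)] The group generated by the half twists about arcs in $U$ is transitive on isotopy classes of simple paths in $U$ from a given deleted arc or point to a remaining marked point.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose $\gamma$ crosses $T$ at least twice, and let $q$ be a marked point not on $\gamma$. The two end segments of $\gamma-T$ do not separate $U-T$. Hence some path in $U-T$ starting at $q$ first meets $\gamma$ in a middle segment. Following this path and then $\gamma$, in either direction, gives two arcs that form a triangle with $\gamma$ and cross $T$ fewer times. Now use induction.

(b) The braid group of $U$ is transitive on these paths. Modulo the normal subgroup generated by half twists, it is generated by pushing any one marked point around loops. The point and the loops can be chosen to miss a given path.
\end{proof}

For a marked point $j$, let $K_j$ be generated by the half twists about the arcs not ending at $j$.

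\begin{lemma}\label{Kj}
For $n\ge4$, each of the following sets generates $K_j$.
\begin{itemize}
\item[(a)] The half twists about a cycle of $n-1$ arcs enclosing $j$.
\item[(b)] The half twists about the arcs disjoint from $\beta$, together with $\sigma_\alpha$. Here $\beta$ ends at $j$, and $\alpha$ is adjacent to $\beta$ at its other endpoint.
\end{itemize}
\end{lemma}

\begin{proof}
In each case there is a line $T$ from $j$ to $\partial D_n$ such that the group generated contains the braid group of the disk $D_n-T$ and the half twist about one arc crossing $T$ once. That braid group is transitive on the arcs crossing $T$ once. Apply Lemma \ref{arcs}(a).
\end{proof}

\subsection{Supports}
Let $S$ be a connected hyperbolic surface of finite type. A \emph{curve} is a simple closed geodesic. The \emph{cells} of a multicurve $M$ are its curves and the components of $S-M$. We regard the latter as punctured surfaces.

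Let $\CRS(f)$ be the canonical reduction system of $f\in\Mod(S)$; see \cite{BLM,FM}. A curve with finite $f$-orbit does not cross $\CRS(f)$. If $f$ preserves $M$ and a component $R$ of $S-M$, then $\CRS(f|_R)=\CRS(f)\cap R$. If $f$ and $h$ commute, then $\CRS(f)\cup\CRS(h)$ is a multicurve containing $\CRS(fh)$.

The components of $S-\CRS(f)$ are the \emph{pieces} of $f$. A piece is \emph{trivial} if $f$ preserves it and induces the identity mapping class on it. The \emph{support} $Y(f)$ is the complement of the union of the trivial pieces. It is a closed set containing $\CRS(f)$, and $f$ has a representative supported in a regular neighborhood of it. A curve that does not cross $\CRS(f)$ either lies in $Y(f)$ or misses $Y(f)$. In the second case $f$ fixes it, with its orientation.

\begin{lemma}\label{supports}
\begin{itemize}
\item[(a)] Suppose $f$ preserves a multicurve $M$, and let $R$ be a component of $S-M$. If $f(R)\ne R$, then $R\subset Y(f)$. If $f(R)=R$, then $Y(f|_R)=Y(f)\cap R$.
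\item[(b)] If $f$ and $h$ commute, then $Y(fh)\subset Y(f)\cup Y(h)$.
\end{itemize}
\end{lemma}

\begin{proof}
The class $f$ is the identity on a component of $S-(M\cup\CRS(f))$ if and only if the piece containing that component is trivial. Indeed, a pseudo-Anosov piece contains no curve of $M$, and a periodic class that is the identity on a hyperbolic subsurface is trivial. This gives (a). For (b), apply (a) to $f$, $h$ and $fh$ with $M=\CRS(f)\cup\CRS(h)$.
\end{proof}

Given $\rho:B_n\to\Mod(S)$ and an arc $\gamma$, put
\[
f_\gamma=\rho(\sigma_\gamma),\qquad \CRS_\gamma=\CRS(f_\gamma),\qquad Y_\gamma=Y(f_\gamma).
\]
For $\gamma=\alpha_i$ we write $f_i$, $\CRS_i$ and $Y_i$.

\begin{definition}
The \emph{depth} of $\rho$ is the largest $s$ for which there are $s$ pairwise disjoint arcs $\gamma$ whose supports $Y_\gamma$ have a common point.
\end{definition}

The choice of the $s$ arcs does not matter, since $B_n$ is transitive on such families. Only the trivial homomorphism has depth $0$. If the depth is positive and less than $\lfloor n/2\rfloor$, then $\rho$ is not cyclic, $Y_\gamma\ne S$, and $\CRS_\gamma\ne\emptyset$.

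We use two theorems of Ivanov \cite[Chapter 7]{Ivanov}. An infinite irreducible subgroup of $\Mod(S)$ contains a pseudo-Anosov element. An infinite normal subgroup of an irreducible subgroup is irreducible.

\begin{lemma}\label{fill}
Suppose $\rho$ is irreducible and $\CRS_1\ne\emptyset$. For any curves $x,y$, there is a pure braid $b$ such that $\rho(b)(y)$ crosses $x$. In particular, for $n\ge3$ no curve is fixed by $\rho(K_j)$.
\end{lemma}

\begin{proof}
Take a large pure power of a braid with pseudo-Anosov image. For the second statement take $y\in\CRS_\gamma$, where $\gamma$ does not end at $j$. Then $x$ crosses $\CRS_{b\gamma}$, so $f_{b\gamma}$ moves $x$.
\end{proof}

\section{Permutation representations of braid groups}\label{sec:perm}

In this section we prove Theorem \ref{perm}. The statement is modeled on the description of subgroups of small index in symmetric groups \cite[Section 5.2]{DM}. The idea of an induction through the cycles of a generator appears in \cite{BGP} for mapping class groups. Note that $\theta_m\le2\theta_{m-1}$.

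Call a disk $D$ \emph{cyclic at $\omega$} if $B_D'$ fixes $\omega$. Equivalently, $\sigma_\gamma\omega$ takes one value $\omega'$ for all arcs $\gamma\subset D$. Given $\omega$ and $\omega'$, call any arc $\gamma$ \emph{good} if $\sigma_\gamma\omega=\omega'$, and \emph{bad} otherwise.

A \emph{star} at a marked point $o$ consists of $m-1$ pairwise adjacent arcs from $o$, called spokes. A set of spokes \emph{spans} its regular neighborhood. If $\beta,\beta'$ are consecutive in the cyclic order, \emph{sliding $\beta'$ over $\beta$} replaces $\beta'$ by the spoke $\sigma_\beta^{\pm2}(\beta')$ on the other side of $\beta$. Any two stars at $o$ are related by slides. Indeed, the stabilizer of $o$ is generated by the rotation of a star and the half twists about the arcs joining consecutive tips \cite{KP}, and these half twists perform slides.

\begin{lemma}\label{star}
Suppose a star has $a$ good spokes, two of which span a disk cyclic at $\omega$. Then all the good spokes together span a disk cyclic at $\omega$, and $|\Omega|\ge\binom{m-2}{a-1}$. In particular $a\notin\{\lfloor m/2\rfloor,\lceil m/2\rceil\}$.
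\end{lemma}

\begin{proof}
Let $D$ be a cyclic disk spanned by at least two good spokes, and let $D^+$ be spanned by these and one more spoke $\beta$. Choose an arc $\gamma\subset D$ disjoint from $\beta$. The group $\langle B_D',\sigma_\gamma^{-1}\sigma_\beta\rangle$ is normalized by $\sigma_\gamma$, and together with $\sigma_\gamma$ it generates $B_{D^+}$. So it equals $B_{D^+}'$. Hence $\beta$ is good if and only if $D^+$ is cyclic. This proves the first assertion.

It also shows that a bad spoke stays bad when slid over a good one, since $D^+$ does not change. So, keeping one good spoke as the first, we can put the other good spokes in any $a-1$ of the remaining $m-2$ positions. Carry each resulting star to a fixed star $\beta_1,\dots,\beta_{m-1}$ by a braid $b$. The points $b\omega$ are distinct, since they have distinct sets $\{i:\sigma_{\beta_i}b\omega=\sigma_{\beta_1}b\omega\}$.
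\end{proof}

\begin{lemma}\label{bigdisk}
Under the hypotheses of Theorem \ref{perm}, each $\omega$ has a cyclic disk $D$ with $|D|\ge m/2+2$.
\end{lemma}

\begin{proof}
By transitivity it suffices to treat one $\omega$. For $m=5,6,7$ we have $|\Omega|\le2,5,9$ respectively. Lin \cite{Lin} proved that a transitive action of $B_m$ is cyclic if $|\Omega|<m$ and $m\ge5$, or if $6<m<|\Omega|<2m$. By Artin \cite{Artin}, a transitive action of $B_7$ on seven points is cyclic or standard. These results settle $m\le7$. Let $m\ge8$ and argue by induction.

Call a pair $(j,Z)$ a \emph{reduction} if $j\in\{1,2,3\}$, the group $Z$ is a solvable group of permutations of $\Omega$ commuting with $B_{m-j}$, and $B_{m-j}$ has an orbit in $\Omega/Z$ of size at most $2^{-j}|\Omega|$.

Suppose there is a reduction. The orbit has size less than $\theta_{m-j}$. By induction there is a disk $D\subset D_{m-j}$ with $|D|\ge(m+1)/2$ such that $B_D'$ preserves some orbit $Z\omega$. It acts there by automorphisms of a transitive $Z$-set, hence through a subquotient of $Z$. Since $|D|\ge5$, the group $B_D'$ is perfect, and so it fixes $\omega$. Extend a star in $D$ to a star in $D_m$. It has $a\ge\lfloor m/2\rfloor$ good spokes. By Lemma \ref{star} we have $a>\lceil m/2\rceil$, and these spokes span the required disk.

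Suppose there is no reduction. We show that the action is cyclic. Taking $(j,Z)=(1,1)$ shows that $B_{m-1}$ is transitive. Taking $(2,\langle\sigma_{m-1}\rangle)$ shows that each cycle length of $\sigma_{m-1}$ occurs more than $|\Omega|/4$ times. So the distinct cycle lengths add up to at most $3$, and either $\sigma_i^2$ or $\sigma_i^3$ acts trivially.

In the first case $\Omega=\Sym_m/H$, where $\Sym_m$ is the symmetric group. The subgroup $H$ is transitive, because $\Sym_{m-1}$ is transitive on $\Omega$. If $H$ has $l\ge2$ blocks of size $k\ge2$, then
\[
|\Omega|\ge\prod_{i=2}^l\binom{ik-1}{k-1}\ge\theta_{2k}\,2^{k(l-2)}\ge\theta_m.
\]
If $H$ is primitive and does not contain the alternating group, then Bochert's theorem \cite[Theorem 3.3B]{DM} gives $|\Omega|\ge\lfloor(m+1)/2\rfloor!\ge\theta_m$. Hence $|\Omega|\le2$.

In the second case let $Z$ be the image of $\langle\sigma_{m-2},\sigma_{m-1}\rangle$. It is a quotient of the solvable group $B_3/\langle\!\langle\sigma_1^3\rangle\!\rangle\cong\mathrm{SL}_2(\mathbb F_3)$ of order $24$. Since $(3,Z)$ is not a reduction, all $Z$-orbits have size less than $8$. Every stabilizer in $\mathrm{SL}_2(\mathbb F_3)$ therefore has even order and contains the unique involution, which is the image of $z_3$. So $z_3$ acts trivially, and $z_4$ acts as $\sigma_3^2\sigma_1^{-2}$ by \eqref{lantern}. This permutation has order dividing $3$. It also equals its inverse, because $z_4$ is central in $B_4$ and an element of $B_4$ exchanges $\sigma_1$ and $\sigma_3$. Thus $\sigma_1$ and $\sigma_3$ act in the same way, and the action is cyclic.
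\end{proof}

\begin{proof}[Proof of Theorem \ref{perm}]
By Lemma \ref{bigdisk}, some star has more than $\lceil m/2\rceil$ good spokes, and they span a cyclic disk. Let $o$ be its center. A slide changes only one spoke, so by Lemma \ref{star} every star at $o$ has the same two properties.

We claim that no slide turns a good spoke into a bad one. Let $D$ be spanned by the good spokes. A good spoke slid over a good spoke stays in $D$. So suppose that $\beta$ is bad, $\beta'$ is good, and the slid spoke, say $\sigma_\beta^2(\beta')$, is bad. For every good spoke $\beta''$, some element of $B_D$ fixes $\beta$ and takes $\beta'$ to $\beta''$. We can choose it in $B_D'$, by correcting with a half twist disjoint from $\beta\cup\beta''$. It then fixes $\omega$ and $\omega'$, so $\sigma_\beta^2(\beta'')$ is bad as well. Slide the other bad spokes over good ones until the good spokes are consecutive and next to $\beta$, on the side of $\beta'$. Now slide the good spokes over $\beta$ one at a time. The resulting star has no good spoke, a contradiction.

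Slides are reversible, so the set $E$ of tips of bad spokes is the same for all stars at $o$. It has at most $\lfloor m/2\rfloor-2$ elements. Any arc with endpoints outside $E$ lies in a disk spanned by good spokes of some star, and so is good.

Finally suppose $E_1$ and $E_2$ are both as in the theorem. Choose $o$ and two other points outside $E_1\cup E_2$. In any star at $o$, all spokes ending outside $E_1\cap E_2$ are good. By Lemma \ref{star} and the previous paragraph, $E_1\cap E_2$ is also as in the theorem.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

From now on put $r=\lfloor n/2\rfloor$. The genus bound enters the proof of Theorem \ref{main1} only through the following proposition, proved in Section \ref{sec:transv}.

\begin{proposition}\label{transv}
Assume $n\ge14$ and \eqref{range}. Every homomorphism $B_n\to\PMod(S_{g,p})$ has a transvection of depth at most $r-5$.
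\end{proposition}

The second statement holds for every surface, and punctures may be permuted. For a homomorphism to $\Mod(S)$ we extend the word \emph{superelliptic} to allow the $n$ ramification points of $\Sigma_d$ to be punctures of $S$. In that case $d=1$ is permitted.

\begin{theorem}\label{rigid}
A nontrivial irreducible homomorphism $\rho:B_n\to\Mod(S)$ of depth at most $n/2-4$ is superelliptic. In particular it has depth one.
\end{theorem}

The hypotheses force $n\ge10$. There are two cases.
\begin{enumerate}
\item The depth is one. In Section \ref{sec:one} we show that $\rho$ is superelliptic.
\item The depth is at least two. In Section \ref{sec:two} we show that this cannot happen.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main1}, assuming these results]
Let $\rho$ be irreducible and not cyclic, and let $\rho'$ be the transvection given by Proposition \ref{transv}. For $\rho'$, each point of the surface misses at least two of the supports $Y_i$ with $i$ odd. So the nontrivial element $\rho'(\sigma_1\sigma_3^{-1})$ has proper support, and hence infinite order. Thus $\rho'(B_n')=\rho(B_n')$ is an infinite normal subgroup of $\rho(B_n)$, and it is irreducible. Therefore $\rho'$ is irreducible, and it is superelliptic by Theorem \ref{rigid}. The ramification points are not punctures, since they are permuted. By irreducibility, each boundary component of $\Sigma_d$ bounds a disk with at most one puncture.
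\end{proof}

\section{Finding the transvection}\label{sec:transv}

This section proves Proposition \ref{transv}. Let $S=S_{g,p}$. A cyclic homomorphism is a transvection of the trivial one, so assume that $\rho$ is not cyclic.

Let $I_0$ be the set of the $r$ odd numbers less than $n$. Put
\[
A=\langle f_i:i\in I_0\rangle,\qquad \CRS=\bigcup_{i\in I_0}\CRS_i,\qquad w_{jk}=f_j^{-1}f_k.
\]
The group $A$ is abelian, and conjugation in $B_n$ realizes every permutation of the $\sigma_i$ with $i\in I_0$. Let $W$ be a component of $S-\CRS$. Each element of $A$ preserving $W$ is periodic or pseudo-Anosov on $W$. Commuting pseudo-Anosov classes have the same pair of foliations. So the signed logarithm of the dilatation is a homomorphism $\lambda$ from the stabilizer of $W$ in $A$ to $\mathbb R$. Its kernel consists of the elements periodic on $W$. Since $w_{jk}w_{kl}=w_{jl}$, we have
\begin{equation}\label{three}
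|\lambda(w_{jk})|=|\lambda(w_{kl})|=|\lambda(w_{jl})|\quad\Longrightarrow\quad\lambda(w_{jk})=0.
\end{equation}

The next proof refines the bound for totally symmetric sets of torsion elements in \cite{CKLP}.

\begin{lemma}
The multicurve $\CRS$ is not empty.
\end{lemma}

\begin{proof}
Suppose it is empty. The $w_{jk}$ with $j\ne k$ are conjugate, so by \eqref{three} they are periodic, of some order $q\ge2$. Suppose $\prod_{j\ge5}w_{1j}^{e_j}=1$. Exchanging the indices $3$ and $j$ and dividing gives $w_{3j}^{e_j}=1$. Hence $\PMod(S)$ contains $(\Z/q)^{r-2}$. Finite subgroups are cyclic when $p>0$, so $p=0$ and $g\ge2$. Note that \eqref{range} implies $6g+2<2^{n-6}$.

A finite abelian subgroup of $\Mod(S)$ has order at most $4g+4$ \cite{Maclachlan}. Since $4^{r-2}\ge2^{n-5}$, we get $q\le3$. The element $f_\gamma^q$ is independent of $\gamma$, and so is central in $\rho(B_n)$. The group $B_5/\langle\!\langle\sigma_1^q\rangle\!\rangle$ is finite for $q\le3$ \cite{Coxeter}. Thus the center of $\rho(B_5)$ has finite index, and $H=\rho(B_5')$ is finite by Schur's theorem. As $H$ is perfect and nontrivial, $|H/Z(H)|\ge60$.

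Put $k=\lfloor n/5\rfloor\ge2$. Disjoint disks give $k$ commuting conjugates of $H$. They generate a finite group that maps onto $(H/Z(H))^k$. The Hurwitz bound gives
\[
60^k\le84(g-1)<14\cdot2^{n-6}\le\tfrac72\cdot32^k,
\]
which is false for $k\ge2$.
\end{proof}

\begin{lemma}\label{orbit}
If a subgroup of $\PMod(S)$ preserves a multicurve, then each of its orbits on the oriented curves of that multicurve has at most $6g+2$ elements.
\end{lemma}

\begin{proof}
Let $M$ be one orbit of curves. The components of $S-M$ fall into at most two orbits, and a component containing a puncture is invariant. So at most two components contain punctures. Keep at most two punctures in each and fill the others. Then $M$ is still a multicurve, and $|M|\le3g-3+4$.
\end{proof}

For $y\in S$ and $j,k\in I_0$, write $j\sim_yk$ if $y\notin Y(w_{jk})$. This is an equivalence relation by Lemma \ref{supports}(b). It depends only on the cell of $\CRS$ containing $y$, and it is unchanged when that cell is moved by $A$. The relation on a curve refines the relations on the two adjacent components.

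\begin{lemma}\label{vote}
Each relation $\sim_y$ has a class $J(y)$ with at least five elements and with at least three more elements than any other class. If a curve $a\in\CRS$ borders a component $W$, then $J(a)\subset J(W)$.
\end{lemma}

\begin{proof}
Fix $i\in I_0$ and an oriented curve $a\in\CRS_i$, and let $W$ be a component of $S-\CRS$ adjacent to $a$. Choose a disk $D$ disjoint from $\alpha_i$ with $|D|=n-2$, containing the other $\alpha_j$ with $j\in I_0$. The group $B_D$ preserves $\CRS_i$. By Lemma \ref{orbit} and \eqref{range}, the orbit of $a$ has size less than both $\theta_{n-2}$ and $\binom{n-2}{r-5}$. So Theorem \ref{perm} gives a set $E=E(a)$ with $|E|\le r-6$.

Let $T_e$ be the set of $j\in I_0-\{i\}$ such that $\alpha_j$ has exactly $e$ endpoints in $E$. Then
\begin{equation}\label{margin}
|T_0|-|T_2|=r-1-(|T_1|+2|T_2|)\ge5.
\end{equation}

We claim that $T_0$ lies in one class of $\sim_a$. The $w_{jk}$ with $j,k\in T_0$ fix the oriented curve $a$, and so preserve $W$. Choose a disk in $D$ that contains the arcs indexed by $T_0$ and misses $E$ and the other arcs indexed by $I_0$. Every permutation of $T_0$ is realized by a braid in this disk. We may take it to have exponent sum zero, by correcting with a power of some $\sigma_j$. Its image fixes $a$ and preserves $\CRS$, so it preserves $W$.

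By \eqref{three}, the $w_{jk}$ are therefore periodic on $W$. Their rotation angles at the puncture $a$ are all equal, and they are additive in $w_{jk}w_{kl}=w_{jl}$. So the angles vanish, and $w_{jk}$ is the identity on $W$. This applies to both sides of $a$. On the union of $a$ with its adjacent components, $w_{jk}$ is thus a power of the Dehn twist about $a$. The exponents are again equal and additive, so they vanish. This proves the claim.

Let $J(a)$ and $J(W)$ be the classes containing $T_0$. If $j\sim_Wk$ and $j,k\ne i$, then $f_j(a)=f_k(a)$, so $\sigma_j(E)=\sigma_k(E)$. Hence an index in $T_1$ is equivalent to no other index except possibly $i$. Every class not containing $T_0$ thus has at most $\max(2,|T_2|+1)$ elements. The lemma follows from \eqref{margin}, as every component borders some curve.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transv}]
Let $I\subset I_0$ omit at most two indices, and put $\CRS_I=\bigcup_{i\in I}\CRS_i$. By Lemma \ref{vote}, $J(y)\cap I$ is the unique largest class of $\sim_y$ on $I$. So it is constant on the cells of $\CRS_I$, and it is invariant under every mapping class that commutes with all $f_i$, $i\in I$. We claim that there is a unique $\phi_I\in\PMod(S)$ preserving $\CRS_I$ such that
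\begin{equation}\label{phi}
y\notin Y(f_j^{-1}\phi_I)\qquad\text{for all }y\in S\text{ and }j\in J(y)\cap I.
\end{equation}
On a component $W$ of $S-\CRS_I$, this condition says that $\phi_I$ agrees with $f_j$ for $j\in J(W)\cap I$. The same $j$ can be used on the whole $A$-orbit of $W$, so these prescriptions permute the components. By the last sentence of Lemma \ref{vote}, the same $j$ can be used on both sides of any given curve. So the maps glue to a mapping class, which is unique up to a multitwist about $\CRS_I$. Condition \eqref{phi} on the curves determines that multitwist. This proves the claim.

By uniqueness, $\phi_I$ commutes with every mapping class that commutes with all $f_i$, $i\in I$. In particular it commutes with $A$ and preserves $\CRS$. It then satisfies \eqref{phi} for $I_0$ as well, so $\phi_I=\phi_{I_0}=:\phi$. Each standard generator commutes with all $\sigma_i$, $i\in I$, for a suitable $I$. Hence $\phi$ centralizes $\rho(B_n)$. For the transvection by $\phi^{-1}$, each point misses at least five of the $r$ supports indexed by $I_0$.
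\end{proof}

\section{Case (1): $\rho$ has depth one}\label{sec:one}

In this section $n\ge10$, and $\rho:B_n\to\Mod(S)$ is irreducible of depth one. So disjoint arcs have disjoint supports. We find the deck group, show that the quotient is planar, and then identify the cover.

\subsection{The subsurface carrying a disk}

\begin{lemma}\label{cross}
If $\alpha$ and $\beta$ are adjacent, then every curve $x\subset Y_\beta$ crosses $\CRS_\alpha$.
\end{lemma}

\begin{proof}
The half twists about arcs disjoint from $\beta$ fix $x$. By Lemmas \ref{Kj}(b) and \ref{fill}, no half twist about an arc adjacent to $\beta$ fixes $x$. If $x$ does not cross $\CRS_\alpha$, it follows that $x\subset Y_\alpha$. But then $f_{\alpha'}$ fixes $x$ for any $\alpha'$ adjacent to $\beta$ and disjoint from $\alpha$, a contradiction.
\end{proof}

For $3\le k\le n$, let $F_k$ be the subsurface filled by $\CRS_1\cup\dots\cup\CRS_{k-1}$. It is obtained from a regular neighborhood by adding the complementary disks and once-punctured disks. We take it to be open, with geodesic frontier.

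\begin{lemma}\label{Fk}
The subsurface $F_k$ is connected and contains $Y_\gamma$ for every arc $\gamma\subset D_k$. The group $B_k$ acts irreducibly on it.
\end{lemma}

\begin{proof}
A frontier curve of $F_k$ crosses no $\CRS_i$ with $i<k$. By Lemma \ref{cross} it misses these $Y_i$. Each component of $Y_i$ contains a curve of $\CRS_i$, so $Y_i\subset F_k$. Hence $B_k$ preserves each component of $F_k$, and $Y_\gamma\subset F_k$ for all $\gamma\subset D_k$. In particular $F_k$ depends only on the disk $D_k$. An invariant multicurve crosses no $\CRS_i$, so there is none inside $F_k$.

The frontier of $F_n$ is invariant, so $F_n=S$ and $\CRS_1\cup\dots\cup\CRS_{n-1}$ is connected. By Lemma \ref{arcs}(b), a product of half twists disjoint from $\alpha_i$ carries the disk about $\alpha_{i-1}\cup\alpha_i$ to the disk about $\alpha_i\cup\alpha_{i+1}$. Its image fixes each curve of $\CRS_i$. So two curves of $\CRS_i$ are connected in $\CRS_{i-1}\cup\CRS_i$ if and only if they are connected in $\CRS_i\cup\CRS_{i+1}$. Each curve of $\CRS_i$ crosses both neighboring multicurves. It follows that the number of components of $\CRS_1\cup\dots\cup\CRS_{k-1}$ is independent of $k\ge3$.
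\end{proof}

We define $F_D$ in the same way for every disk with $|D|\ge3$.

\subsection{The deck group}
The restrictions of $\rho(z_{n-1})$ and $\rho(z_n)$ to $F_{n-1}$ commute with the irreducible action of $B_{n-1}$, so their canonical reduction systems are empty. They preserve $\CRS_1$, so they are periodic. Let $G\subset\Mod(F_{n-1})$ be the finite abelian group they generate. Realize $G$ by isometries of a complete hyperbolic metric on $F_{n-1}$, and use this metric from now on. Then $G$ preserves $\CRS_\gamma$, $Y_\gamma$ and $F_D$ for all arcs and disks in $D_{n-1}$.

\begin{lemma}\label{outside}
Let $D\subset D_{n-1}$ with $|D|\ge3$. A braid supported outside $D$ acts on $F_D$ as an element of $G$.
\end{lemma}

\begin{proof}
The group of such braids is generated by the half twists outside $D$, the twist $z_n$, and the point push $z_nz_{n-1}^{-1}$. The support of the image of such a half twist misses the connected graph that fills $F_D$. So it acts trivially on $F_D$.
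\end{proof}

We will use the following consequence of the Alexander method \cite[Section 2.3]{FM}. Consider multicurves indexed by a path, or by a cycle of length at least four, such that only consecutive ones meet, and they meet transversely with connected union. The union is a ribbon graph. It is encoded by its set of half-edges and two permutations: rotation about a vertex, and passage to the other end of an edge. A mapping class taking one such family to another induces a well-defined isomorphism of ribbon graphs. The first permutation can be read from pairs of consecutive multicurves, and the second from consecutive triples. So isomorphisms defined on all consecutive triples glue, provided they agree on the consecutive pairs.

\begin{lemma}\label{planar}
The surface $F_3/G$ has genus zero.
\end{lemma}

\begin{proof}
Let $6\le k\le8$. We first show that $F_k/G$ and $F_{k+1}/G$ have the same genus. Close the chain $\alpha_1,\dots,\alpha_{k-1}$ to a cycle in two ways: by an arc $\alpha\subset D_k$, and by an arc $\alpha'\subset D_{k+1}$ such that the cycle encloses the marked point $k+1$. Put
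\[
\Gamma=\CRS_1\cup\dots\cup\CRS_{k-1}\cup\CRS_\alpha,\qquad
\Gamma'=\CRS_1\cup\dots\cup\CRS_{k-1}\cup\CRS_{\alpha'}.
\]
The graph $\Gamma$ fills $F_k$. The graph $\Gamma'$ fills $F_{k+1}$. Indeed, a curve in $F_{k+1}$ that does not cross $\Gamma'$ misses the corresponding supports by Lemma \ref{cross}. This contradicts Lemmas \ref{Kj}(a) and \ref{fill} for the action of $B_{k+1}$ on $F_{k+1}$.

Choose $b\in B_{k+1}$ taking the chain $\alpha_{k-2},\alpha_{k-1},\alpha,\alpha_1,\alpha_2$ to the chain $\alpha_{k-2},\alpha_{k-1},\alpha',\alpha_1,\alpha_2$. It can be taken to be the identity near $\alpha_1\cup\alpha_2$ and near $\alpha_{k-2}\cup\alpha_{k-1}$. By Lemma \ref{outside}, $\rho(b)$ acts on each of $\CRS_1\cup\CRS_2$ and $\CRS_{k-2}\cup\CRS_{k-1}$ as an element of $G$.

Map the half-edges of $\Gamma$ to those of $\Gamma'$ by $\rho(b)$ at the vertices on $\CRS_\alpha$, and by the identity at the other vertices. This map commutes with $G$. On $G$-orbits of half-edges, its restriction to each consecutive triple is induced either by the identity or by $\rho(b)$. So it respects both permutations on the sets of $G$-orbits. These permutations determine the genus of the quotient of the filled surface. This proves the assertion.

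Hence $F_6/G$ and $F_9/G$ have the same genus. Let $D$ be the disk about $\alpha_7\cup\alpha_8$. Then $F_D$ and $F_6$ are disjoint subsurfaces of $F_9$, so $F_D/G$ has genus zero. An element of $\rho(B_9)$ carries $F_D$ to $F_3$ and commutes with $G$.
\end{proof}

\subsection{Identifying the cover}
Let $P_k$ be the set of \emph{special points} of $F_k/G$: the cone points and the images of punctures of $S$. We treat them as marked points. By the Birman--Hilden theorem \cite{BH,MH}, the centralizer of $G$ in $\Mod(F_k)$ maps to the mapping class group of the marked quotient, with kernel $G$. The same theorem, applied to the trivial pieces, shows that $f_\gamma$ has a representative that commutes with $G$ and is supported near $Y_\gamma$, for each $\gamma\subset D_{n-1}$. The induced class $\bar f_\gamma$ is supported near $Y_\gamma/G$.

\begin{lemma}\label{disk}
The quotient $F_3/G$ is a disk with three special points, which $B_3$ permutes transitively.
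\end{lemma}

\begin{proof}
By Lemma \ref{outside}, $z_4$ acts trivially on $P_4$, and $z_3$ acts trivially on $P_3$. Since $\rho(B_3)$ is supported in $F_3$, the element $z_3$ acts trivially on all of $P_4$. By \eqref{lantern}, $\sigma_1^2$ and $\sigma_3^2$ act on $P_4$ in the same way. They have disjoint supports, so both act trivially. Thus $B_4$ acts on $P_4$ through $\Sym_4$, and no point is moved by two disjoint transpositions.

A point moved by all of $(12),(23),(13)$ would be fixed by $(34),(14),(24)$, which generate $\Sym_4$. So every $B_3$-orbit in $P_3$ has size $1$ or $3$, and contains a point fixed by $\Delta=\sigma_1\sigma_2\sigma_1$. Also $F_3/G$ has a boundary component, because $F_3$ misses $Y_4$, and $B_3$ fixes all its boundary components.

The element $\Delta^2=z_3$ acts on $F_3$ as an element of $G$. The element $\Delta$ does not, since it exchanges $\CRS_1$ and $\CRS_2$. Regard $F_3/G$ as a marked sphere, using Lemma \ref{planar}. Then $\Delta$ induces a rotation of order two, which fixes at most two marked points. So the boundary components and the orbits in $P_3$ number at most two in total. The image of $B_3$ is infinite, so there are at least four marked points. The lemma follows.
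\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid} in Case (1)]
A disk with three marked points does not contain two disjoint curves, and $Y_1$ misses the frontier of $F_3$. So $Y_1/G$ lies in a disk about an arc $\bar\alpha_1$ joining two special points. Hence $\bar f_1$ is the $e$-th power of the half twist about $\bar\alpha_1$, for some $e\ne0$. By conjugation, $\bar f_i$ is the $e$-th power of the half twist about an arc $\bar\alpha_i$ for each $i\le n-2$.

The braid group of $F_3/G$ modulo its center is $\mathrm{PSL}_2(\Z)$. There $\bar f_1\bar f_2\bar f_1$ has trace $\pm(2-2e^2t^2)$, where $t$ is the intersection number of the two curves on the torus corresponding to $\bar\alpha_1$ and $\bar\alpha_2$. This element has order two, so its trace is zero. Thus $e=\pm1$ and $t=1$, which means that $\bar\alpha_1$ and $\bar\alpha_2$ are adjacent. Non-consecutive $\bar\alpha_i$ are disjoint, because their supports are. So $\bar\alpha_1,\dots,\bar\alpha_{n-2}$ is a chain in $F_{n-1}/G$.

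The $f_i$ commute with $G$, so the local monodromies at the $n-1$ vertices of this chain are equal. They generate $G$, by Lemma \ref{disk} and the connectedness of $F_3$. Thus $G$ is cyclic, of some order $d$. Either all of the vertices are punctures or none is. Let $\Sigma_d[i,j]\subset\Sigma_d$ be the part over the standard disk containing the points $i,\dots,j$. Taking the preimage of a neighborhood of the chain gives an embedding
\[
\iota:\Sigma_d[1,n-1]\to S,
\]
which reverses orientation if $e=-1$. It carries $\tilde\sigma_i$ to $f_i$ for $i\le n-2$. We choose it to carry the reduction systems $\tilde\CRS_i$ and supports $\tilde Y_i$ of these $\tilde\sigma_i$ to $\CRS_i$ and $Y_i$.

It remains to add the last generator. Put $\delta=\sigma_1\cdots\sigma_{n-1}$. The embedding $\iota'=\rho(\delta)\,\iota\,\tilde\delta^{-1}$ of $\Sigma_d[2,n]$ carries $\tilde\sigma_i$ to $f_i$ for $2\le i\le n-1$. Now $\tilde\sigma_{n-1}$ is trivial on $\Sigma_d[1,n-2]$, the class $f_{n-1}$ is trivial on the image of this subsurface, and $\iota$ is $B_{n-1}$-equivariant. So $\iota$ and $\iota'$ are isotopic on $\Sigma_d[2,n-1]$. They therefore glue to an isomorphism of ribbon graphs
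\[
\tilde\CRS_1\cup\dots\cup\tilde\CRS_{n-1}\longrightarrow\CRS_1\cup\dots\cup\CRS_{n-1}.
\]
Extend it over the complementary regions inside each $\tilde Y_i$, using $\iota$ or $\iota'$. The result is an embedding of a regular neighborhood of $\bigcup\tilde Y_i$, which is $\Sigma_d$. It carries every $\tilde\sigma_i$ to $f_i$.
\end{proof}

\section{Case (2): $\rho$ cannot have depth at least two}\label{sec:two}

Suppose that $\rho:B_n\to\Mod(S)$ is irreducible of depth $s$, where $2\le s\le n/2-4$. We find a subsurface on which a smaller braid group acts with depth one. Then we show that the translates of its curves do not fill $S$.

Choose disjoint arcs $\beta_1,\dots,\beta_s$. The set $X=\bigcap Y_{\beta_i}$ is a nonempty proper closed union of cells of $\bigcup\CRS_{\beta_i}$. So it contains a curve $a$ bordering a component outside $X$. After renumbering, $a$ borders a trivial piece of $f_\beta$, where $\beta=\beta_s$. Then $a\in\CRS_\beta$ and $f_\beta(a)=a$.

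Let $E$ be the set of endpoints of $\beta_1,\dots,\beta_{s-1}$. Call a marked point \emph{free} if it is not in $E$, and an arc \emph{free} if its endpoints are free. Choose a disk $D$ that contains $\beta$ and all free points and misses $\beta_1,\dots,\beta_{s-1}$. Then $|D|\ge10$.

\p{Step 1. There is a subsurface $R\supset a$ on which $B_D$ acts irreducibly with depth one.}

Let $M$ be a maximal $\rho(B_D)$-invariant multicurve containing $\CRS_{\beta_1}\cup\dots\cup\CRS_{\beta_{s-1}}$. The curve $a$ does not cross $M$. Choose disjoint arcs $\gamma_1,\gamma_2\subset D$, both adjacent to $\beta$. Since the depth is $s$, no point of $a$ lies in both $Y_{\gamma_1}$ and $Y_{\gamma_2}$. Say $a\not\subset Y_{\gamma_1}$.

Suppose $a\in M$. Then $a$ does not cross $\CRS_{\gamma_1}$, so it is fixed by $f_{\gamma_1}$ as well as by $f_\beta$. But $f_\beta f_{\gamma_1}$ conjugates $f_\beta$ to $f_{\gamma_1}$, so $a\subset Y_\beta$ implies $a\subset Y_{\gamma_1}$. This is a contradiction.

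So $a$ lies in a component $R$ of $S-M$, and $R\subset Y_{\beta_i}$ for $i<s$. The class $f_\beta$ preserves $R$. By Lemma \ref{supports}(a), so do $f_{\gamma_1}$ and all $f_\gamma$ with $\gamma\subset D$ disjoint from $\beta$, since their supports do not contain $a$. These half twists generate $B_D$, so $B_D$ preserves $R$. The action on $R$ is irreducible because $M$ is maximal. It is nontrivial because $a\in\CRS_\beta$. It has depth one because $R\subset Y_{\beta_i}$ for $i<s$.

For $\gamma\subset D$, put $c(\gamma)=\CRS_\gamma\cap R$. By Lemma \ref{Fk}, for a triangle in $D$, each of the three multicurves $c(\gamma)$ lies in the subsurface filled by the other two.

\p{Step 2. If $\gamma$ is a free arc disjoint from $\beta$, then $c(\beta)$ misses $Y_\gamma$.}

Let $x\in c(\beta)$, so that $x\subset X$. Consider the set of free arcs $\gamma$ disjoint from $\beta$ for which $x$ misses $Y_\gamma$. Their half twists fix $x$, so if the set contains two sides of a triangle, it contains the third. It contains the arcs missing all the $\beta_i$, because the depth is $s$. By Lemma \ref{arcs}(a), it suffices to treat an arc $\gamma$ that crosses one $\beta_i$ once and misses the others. Say it crosses $\beta_1$.

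Suppose $x$ meets $Y_\gamma$. Since $\gamma$ is disjoint from $\beta$, the curve $x$ does not cross $\CRS_\gamma$, and so $x\subset Y_\gamma$. The two halves of $\gamma$ do not separate the complement of the $\beta_i$. So there is a free arc $\gamma'$, disjoint from $\gamma$, which crosses $\beta_1$ once next to $\gamma$ and misses the other $\beta_i$. Two half twists missing all the $\beta_i$, one for each half of $\gamma$, carry $\gamma$ to $\gamma'$. They fix $x$, so $x\subset Y_{\gamma'}$. The $s+1$ disjoint arcs $\gamma,\gamma',\beta_2,\dots,\beta_s$ now contradict the definition of $s$.

\p{Step 3. A family of multicurves indexed by all free arcs.}

Let $H\subset B_n$ be the stabilizer of $E$. For a free arc $\gamma$, put
\[
\OO(\gamma)=\bigcup\{\rho(b)\,c(\beta):b\in H,\ b\beta=\gamma\}\subset\CRS_\gamma.
\]
These multicurves are nonempty and $H$-equivariant. By Step 2,
\begin{equation}\label{miss}
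\OO(\gamma)\cap Y_{\gamma'}=\emptyset\qquad\text{for disjoint free arcs }\gamma,\gamma'.
\end{equation}
We claim that if $\gamma,\gamma',\gamma''$ is a triangle of free arcs, then any curve $x$ crossing $\OO(\gamma)$ also crosses $\OO(\gamma')$ or $\OO(\gamma'')$. By equivariance we may assume that $\gamma=\beta$ and that $x$ crosses $c(\beta)$. A neighborhood of the triangle is a neighborhood of the union of $\beta$ with a path from $\beta$ to a free point. By Lemma \ref{arcs}(b), a product of half twists about free arcs disjoint from $\beta$ moves it into $D$. By Step 2, this product fixes $c(\beta)$. So we may assume that the triangle lies in $D$. The claim then follows from the end of Step 1.

\p{Step 4. The contradiction.}

Choose disjoint free arcs $\alpha,\alpha'$. Since $s\ge2$, there is a curve $x\subset Y_\alpha\cap Y_{\alpha'}$. Let $U$ be obtained from $D_n$ by deleting $E$ and the endpoints of $\alpha$ and $\alpha'$. An arc $\gamma\subset U$ crossing $\alpha\cup\alpha'$ at most once is disjoint from one of them. So $\OO(\gamma)$ misses $x$, by \eqref{miss}. By Step 3 and Lemma \ref{arcs}(a), the curve $x$ crosses $\OO(\gamma)$ for no arc $\gamma\subset U$. The union of these multicurves is invariant under the pure braid group. This contradicts Lemma \ref{fill} and completes the proofs of Theorems \ref{rigid} and \ref{main1}.\qed

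\section{Reducible homomorphisms}\label{sec:red}

In this section we prove Theorem \ref{main2}. For $n\ge18$ and $g<n(n-3)/2$ we have
\[
6g+2<3n(n-3)\le\min\left\{\binom n3,\binom{n-4}4\right\},
\]
so \eqref{range} holds. For $14\le n\le17$, condition \eqref{range} implies both $g<n(n-3)/2$ and $6g+2<\binom n3$. By Proposition \ref{transv} we may assume that $\rho$ has depth at most $r-5$.

Let $S=S_{g,p}$, and let $M$ be a maximal invariant multicurve. On each invariant component of $S-M$, the action is irreducible, and so it is trivial or superelliptic by Theorem \ref{rigid}.

\begin{lemma}
The homomorphism $\rho$ has depth at most one.
\end{lemma}

\begin{proof}
Let $x$ be an oriented curve of $M$ or a component of $S-M$. By Lemma \ref{orbit}, its orbit has at most $6g+2$ elements. So Theorem \ref{perm} gives a set $E(x)$ with at most two elements. Let $D$ be any disk containing exactly the marked points outside $E(x)$. It contains $r-1$ disjoint arcs, and one of their supports does not contain $x$. So $B_D$ fixes $x$. In particular $x$ is invariant if and only if $E(x)$ is empty. If $x$ is a curve, conjugation in $B_D$ shows that $x$ misses $Y_\gamma$ for all $\gamma\subset D$.

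We claim that if $x=R$ is a non-invariant component, then $B_D$ acts trivially on $R$. The translates of $R$ contain no punctures of $S$. No component of the complement of their union is a punctured disk, since such a disk would be invariant, and so would the adjacent translate. Filling the punctures therefore gives
\begin{equation}\label{euler}
\binom n{|E(R)|}\,|\chi(R)|\le2g-2<n(n-3).
\end{equation}
In particular $|\chi(R)|\le n-4$.

Cut $R$ along a maximal $B_D$-invariant multicurve. There are at most $n-4$ components, each with at most $n-2$ punctures. By Lin's theorem, $B_D$ permutes the components through a cyclic group. By the depth bound it therefore preserves each of them. If it acts trivially on each, then it acts on $R$ by commuting multitwists. That action is cyclic, and again trivial by the depth bound.

Otherwise $B_D$ acts superelliptically on some component, by Theorem \ref{rigid}, since $r-5\le|D|/2-4$. Then $|\chi(R)|\ge2$, so \eqref{euler} excludes $|E(R)|=2$. Thus $|D|=n-1$, and the component has too few punctures for the ramification points to be punctures. So $d\ge2$, and $R$ has genus at least $(n-3)/2$. As $R$ has at least $n$ translates, $g\ge n(n-3)/2$. This contradiction proves the claim.

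Let $a$ be a boundary curve of a non-invariant component $R$. Equivariance gives $E(R)\subset E(a)$, and the claim gives $E(a)\subset E(R)$. So $E$ is constant on each component of the union of the non-invariant cells. Such a component is not all of $S$, since $E$ is nonempty and equivariant. Hence it contains a curve $a$ bordering an invariant component of $S-M$. There $a$ is a puncture moved by $B_n$, so it is a ramification point, and $|E(a)|=1$.

We conclude that a non-invariant cell meets $Y_\gamma$ only if $\gamma$ ends at one particular marked point. An invariant curve meets no $Y_\gamma$, and the action on each invariant component has depth at most one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $X_j$ be a regular neighborhood of the union of the cells $x$ with $E(x)=\{j\}$. By the preceding proof, its boundary consists exactly of the $j$-th ramification punctures of the invariant components. Regard these punctures as holes. Each invariant component with nontrivial action then contains an embedded $\Sigma_d$ or $\Sigma_d^\circ$, on which $f_i$ acts as $\tilde\sigma_i$.

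The class $f_i$ exchanges $X_i$ and $X_{i+1}$. Its support misses the other $X_j$ and all invariant curves. So $f_i$ has a representative of the form described in the introduction, where any twisting about the holes is absorbed into $u_i$ and $v_i$. The homomorphism $\Mod(X_{i+1},\partial X_{i+1})\to\Mod(S)$ is injective, because no complementary component is a disk, a once-punctured disk or an annulus; see \cite[Section 3.6]{FM}. So the braid relation implies \eqref{uv}.
\end{proof}

\section{Corollary \ref{maincor} and the sharpness of the bounds}\label{sec:sharp}

Transvection does not change the restriction of a homomorphism to $B_n'$. We use this to distinguish the examples below from those in our theorems.

\begin{proof}[Proof of Corollary \ref{maincor}]
For $n\ge16$ and $g\le n-2$, Theorem \ref{main2} applies. In the sum produced by its proof, no component of $X_j$ is a disk. A component of positive genus would give $g\ge n$. A component with at least two boundary circles would join two of the embedded surfaces in $n$ places, giving $g\ge n-1$. So the $X_j$ are empty, and $g$ is at least the sum of the genera $g_d$ of the summands.

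We have $2g_2=n-2$ for even $n$, and $2g_2=n-1$ for odd $n$. We have $g_3=n-2$ if $3\mid n$, and $g_3=n-1$ otherwise. For $d\ge4$ we have $g_d\ge3(n-2)/2\ge n-1$. So if $g<g_0=\min(2g_2,g_3)$, there is at most one summand, and it has $d=2$.

The closed surface of genus $g_0$ contains $\Sigma_3$ or two disjoint copies of $\Sigma_2$. In the resulting sum, the image of $\sigma_1\sigma_3^{-1}$ is not of the form $T_aT_b^{-1}$ for Dehn twists $T_a,T_b$. So the sum is not a transvection of a trivial or standard homomorphism.
\end{proof}

\p{The bound in Theorem \ref{main1}.}
Consider the cover of the sphere branched over $x_1,\dots,x_n$ whose deck group is $H_1(S^2-\{x_1,\dots,x_n\};\Z/2)\cong(\Z/2)^{n-1}$. This is the generalized Humbert curve, of genus $1+2^{n-3}(n-4)$. Every braid has a unique lift fixing a chosen point over $\infty$, and these lifts define a homomorphism. All points over the $x_i$ are ramified, so pseudo-Anosov classes of the marked sphere lift to pseudo-Anosov classes. Hence the homomorphism is irreducible.

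The preimage of $\alpha_1\cup\alpha_3$ consists of $2^{n-2}$ disjoint curves, and they form the canonical reduction system of the lift of $\sigma_1\sigma_3^{-1}$. For a cyclic or superelliptic homomorphism, that system has at most four curves. So the conclusion of Theorem \ref{main1} fails in this genus.

\p{The bound in Theorem \ref{main2}.}
Let $n$ be odd, and let $X$ have genus $(n-3)/2$ and one boundary component. It contains a chain of $n-2$ curves, which gives a homomorphism $B_{n-1}\to\Mod(X,\partial X)$. The stabilizer of a marked point in $B_n$ maps to $B_{n-1}$ by forgetting that point. Inducing the composition to $B_n$ gives a homomorphism
\[
B_n\longrightarrow\Mod(X,\partial X)^n\rtimes B_n.
\]
The target acts on the closed surface of genus $n(n-3)/2$ obtained by gluing copies $X_1,\dots,X_n$ of $X$ into the holes of $\Sigma_1^\circ$ and capping the outer boundary.

Let $P$ and $Q$ be the actions of $\sigma_1\sigma_3^{-1}$ and $\sigma_5\sigma_7^{-1}$ on homology. Then $Q$ preserves $H_1(X_1)$ and acts nontrivially on it, while $P$ carries it to $H_1(X_2)$. So $(P-1)(Q-1)\ne0$. In a superelliptic sum these two braids act with disjoint supports, which forces $(P-1)(Q-1)=0$. So the conclusion of Theorem \ref{main2} fails in this genus.

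\end{document}
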